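\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Sp{\mathbb S}
\def\D{\mathbb D}
\def\n{\mathbf n}
\def\db{\bar\partial}
\def\eps{\varepsilon}
\def\qed{\hfill$\square$\medskip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}

\title{Minimal Hypersurfaces in a Halfspace,\\ in a Slab and in a Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\em We construct a non flat minimal hypersurface with vanishing second homology, properly immersed in $\R^4$ and contained in a halfspace. We prove that no such hypersurface lies in a slab. The construction slides a family of rotational barriers. It also gives, for every $n\ge3$, a complete minimal hypersurface properly immersed in the unit ball of $\R^{n+1}$, so that Calabi's conjecture on the unboundedness of complete minimal hypersurfaces fails in every dimension.}
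\end{abstract}

\section{Introduction}

By the halfspace theorem of D. Hoffman and W. Meeks \cite{HM}, planes are the only minimal surfaces that are properly immersed in $\R^3$ and lie in a halfspace. In $\R^4$ the catenoid $\Sp^2\times\R$ lies in a slab. S. Aryan and A. McWeeney \cite{AM} asked whether topology accounts for this difference: {\em is a minimal hypersurface $\Sigma$ in a halfspace of $\R^4$, with $H_2(\Sigma;\mathbb Z_2)=0$, necessarily flat?} They gave a positive answer for hypersurfaces with bounded curvature, without assuming properness.

We settle the question in the class considered by Hoffman and Meeks, that of proper immersions with no condition on the curvature. The answer is negative in a halfspace and positive in a slab. Let $\D$ be the open unit disk.

\begin{theo}\label{half}
There is a proper minimal immersion of $\D\times\Sp^1$ into $\R^4$ whose image lies in a halfspace and is not a hyperplane.
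\end{theo}

\begin{theo}\label{slab}
Let $\Sigma$ be a connected minimal hypersurface, properly immersed in $\R^4$, with $H_2(\Sigma;\mathbb Z_2)=0$. If $\Sigma$ lies in a slab, or if it lies in a halfspace and has cubic volume growth, then it is a hyperplane.
\end{theo}

The same construction applies to an older problem. E. Calabi \cite{Ca} conjectured that a complete minimal hypersurface of Euclidean space is unbounded. N. Nadirashvili \cite{Na} found a counterexample in $\R^3$, and F. Mart\'\i n and S. Morales \cite{MM} found counterexamples that are proper in convex domains of $\R^3$. These results rely on the Weierstrass representation, and we know of no earlier bounded example of higher dimension and codimension one.

\begin{theo}\label{ball}
For every $n\ge3$ there is a complete minimal immersion of $\D\times\Sp^{n-2}$ into the open unit ball of $\R^{n+1}$ which is proper in that ball.
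\end{theo}

Our use of barriers resembles the argument of B. Nelli and R. Sa Earp \cite{NS} for $H=\frac12$ surfaces in $\mathbb H^2\times\R$. They move a family of non compact rotational surfaces, whose behavior at infinity forces the first contact to occur at a finite point. We also move rotational barriers. Ours have infinite flux, which lets us lift them by compactly supported changes, so all contacts again occur in a compact set. We then use the following converse of the maximum principle.

\medskip
{\bf Pushing Principle.} {\em At a point of a strictly mean convex barrier there is a small minimal disk which touches it from the outside. Attaching such disks along the boundary of a minimal surface lets the barrier advance.}
\medskip

For minimal surfaces in Euclidean space this is the Riemann--Hilbert method of Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c and L\'opez \cite{AF,ADFL1,ADFL2}. We apply it to the profile surface of a rotational hypersurface. The profile has no holomorphic representation, and the main new step is to attach the disks by solving a nonlinear $\db$ equation (Proposition \ref{RH}). In the proof of Theorem \ref{slab}, rotational comparison functions are used in integrated form.

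We do not claim that our examples are embedded, and they are not simply connected when $n=3$. The following problem is left open.

\medskip
{\bf Question.} {\em Is there an example as in Theorem \ref{half} which is embedded, or one which is diffeomorphic to $\R^3$?}

\section{Rotational Hypersurfaces}

Let $k=n-2\ge1$. Write the points of $\R^{n+1}$ as $(x_1,x_2,\rho\,\omega)$, with $\rho\ge0$ and $\omega\in\Sp^k$. Sets and functions invariant under the rotations of $\omega$ are called {\em invariant}. We identify them with their traces on $\R^3_+=\{(x_1,x_2,\rho):\rho>0\}$. A surface $X$ in $\R^3_+$ with unit normal $\n$ generates a minimal hypersurface exactly when its mean curvature vector (the trace of the second fundamental form) is $(k/\rho)\,\n_3\,\n$.

We use the spinor representation of surfaces (cf.\ \cite{Ko}). For $\psi=(a,b)\in\C^2$ put $\psi^*=(\bar b,-\bar a)$ and
\[
Q(\psi)=\big(a^2-b^2,\ i(a^2+b^2),\ 2ab\big),\qquad
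V(\psi)=\big(2\re a\bar b,\ -2\im a\bar b,\ |b|^2-|a|^2\big).
\]
Then $Q\cdot Q=V\cdot Q=0$, $|Q|^2=2|\psi|^4$, $|V|=|\psi|^2$ and $Q'(\psi)\psi^*=2V(\psi)$. The map $V:\Sp^3\to\Sp^2$ is the Hopf fibration, so closed curves in $\Sp^2$ have closed lifts.

Let $\Gamma(\psi)=\frac k4V_3(\psi)\psi^*$, a real cubic polynomial. For $p\in\R^3_+$ consider the system
\begin{equation}\label{eq}
\db\psi=\frac{\Gamma(\psi)}{\rho},\qquad X(z)=(x_1,x_2,\rho)(z)=p+\re\int_0^zQ(\psi)\,d\zeta ,
\end{equation}
where the integral is taken along the radius.

Suppose $\psi$ is a continuous weak solution with $\rho>0$. Then $\psi\in W^{1,q}_{loc}$ for all $q<\infty$, and $\db Q=kV_3V/2\rho$ is real. Hence $\re(Q\,dz)$ is closed, $X_z=Q/2$, and $\psi$ is smooth by elliptic regularity. Where $\psi\ne0$, the map $X$ is a conformal immersion with length element $|\psi|^2|dz|$ and normal $\n=V/|V|$, and
\begin{equation}\label{lap}
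\Delta X=|\psi|^4(k/\rho)\,\n_3\,\n .
\end{equation}
So $X$ generates a minimal hypersurface. If $\psi$ is a solution and $g$ is holomorphic with $g(0)=0$, then $\sqrt{g'}\,\psi\circ g$ is a solution, with surface $X\circ g$.

A {\em disk} is a solution $(X,\psi)$ which is smooth on $\overline\D$, with $\rho>0$ and $\psi\neq0$ everywhere. We write $d(X)$ for the intrinsic distance from $0$ to $\partial\D$. The Cauchy transform
\[
Tg(z)=\frac1\pi\int_\D\frac{g(\zeta)}{z-\zeta}\,dA(\zeta)
\]
satisfies $\db Tg=g$. It is compact from $L^\infty$ to $C(\overline\D)$ and bounded from $C^{1,\alpha}(\overline\D)$ to $C^{2,\alpha}(\overline\D)$ \cite{Ve}.

Fix $\eps_0\in(0,\frac18]$. It depends only on $k$ and is chosen in the proof of Proposition \ref{RH}.

\begin{lem}\label{small}
There is a smooth positive function $t_*$ of $(p,\sigma,\lambda)\in\R^3_+\times(\C^2\setminus0)\times\C$, and there are solutions $(Y,\varphi)(p,\sigma,\lambda;\zeta)$ of \eqref{eq} on $|\zeta|\le t_*$, such that
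\[
Y(0)=p,\quad Y_\zeta(0)=\tfrac12Q(\sigma),\quad Y_{\zeta\zeta}(0)=\lambda V(\sigma),
\]
\[
\varphi(0)=\sigma,\quad |\varphi-\sigma|\le\tfrac14|\sigma|,\quad t_*|\varphi|^2\le\eps_0\,\rho(p).
\]
The function $\varphi(t_*\,\cdot)\in C^{2,\alpha}(\overline\D)$ depends smoothly on the parameters.
\end{lem}

{\bf Proof.} Put $T_0g=Tg-Tg(0)-\zeta\,\partial Tg(0)$. On $\overline\D$ consider
\[
\tilde\varphi=\sigma+t\lambda\sigma^*\zeta+t\,T_0\big(\Gamma(\tilde\varphi)/\rho\big),\qquad
\rho=\rho(p)+t\re\int_0^\zeta Q_3(\tilde\varphi).
\]
For $t$ small, locally uniformly in the parameters, the right side is a contraction of a small ball about $\sigma$ in $C^{1,\alpha}$. Choose $t=t_*$ smooth and small enough, and set $\varphi(\zeta)=\tilde\varphi(\zeta/t_*)$. Then $\partial\varphi(0)=\lambda\sigma^*$, which gives the value of $Y_{\zeta\zeta}(0)$. Smooth dependence follows from the implicit function theorem. \qed

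We now attach these small disks to the boundary of a given one. The admissible size $t_*$ does not depend on the given disk, and this is what allows the step to be iterated. We write $z=re^{i\theta}$.

\begin{prop}\label{RH}
Let $(X_0,\psi_0)$ be a disk and $p_\theta=X_0(e^{i\theta})$. Let $\sigma,\lambda,t$ be smooth periodic functions of $\theta$, with $\sigma\ne0$ and $0<t<t_*(p_\theta,\sigma,\lambda)$. Put $Y_\theta(\zeta)=Y(p_\theta,\sigma,\lambda;t\zeta)$. Given $\eta>0$ and $r_1<1$, there are $r_2\in(r_1,1)$ and a disk $(X,\psi)$ such that:
\begin{itemize}
\item[(i)] $|X-X_0|+|\psi-\psi_0|<\eta$ for $r\le r_2$;
\item[(ii)] $\dist(X(z),Y_\theta(\overline\D))<\eta$ for $r\ge r_2$, and $\dist(X(e^{i\theta}),Y_\theta(\partial\D))<\eta$;
\item[(iii)] $d(X)>d(X_0)+\frac12\min t|\sigma|^2$.
\end{itemize}
\end{prop}

{\bf Proof.} Adding $\xi\,\psi_0^*/|\psi_0|^2$ to $\sigma$, with $\xi\in\C$, subtracts $\xi$ from $\det(\psi_0,\sigma)$. A smooth curve has measure zero in $\C$. So, after an arbitrarily small change, $\sigma(\theta)$ and $\psi_0(e^{i\theta})$ are linearly independent for all $\theta$.

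Let $\varphi_\theta(\zeta)=\sqrt t\,\varphi(p_\theta,\sigma,\lambda;t\zeta)$ be the spinor of $Y_\theta$. Let $\rho_0$ be the third coordinate of $X_0$ and $\rho_\theta=\rho_0(e^{i\theta})$. Then $|\varphi_\theta|^2\le\eps_0\rho_\theta$. For a large integer $N$ put
\[
\nu=2N+1,\qquad m=\lfloor N/4\rfloor,\qquad w(z)=\sqrt\nu\,z^N\varphi_\theta(z^\nu),
\]
and let $y(z)$ be the third coordinate of $Y_\theta(z^\nu)$. By the invariance of \eqref{eq} under $z\mapsto z^\nu$,
\begin{equation}\label{w}
\begin{gathered}
\db w=\frac{\Gamma(w)}{y}+O(\sqrt N\,r^{N-1}),\\
|w|^2\le\eps_0\rho_\theta\,\nu r^{2N},\qquad |y-\rho_\theta|\le\eps_0\rho_\theta r^\nu .
\end{gathered}
\end{equation}
The error term comes from the dependence on $\theta$. We look for a solution $\psi=\psi_0+w+v$, with $X(0)=X_0(0)$.

\medskip
{\em Step 1. Two right inverses of $\db$.} For $M>0$ define
\begin{align*}
T_Mg(z)&=\frac1\pi\int_\D\frac{e^{M\bar\zeta(z-\zeta)}g(\zeta)}{z-\zeta}\,dA,\\
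Sg(z)&=\frac1m\sum_{j=m}^{2m-1}z^j\,T(\zeta^{-j}g)(z).
\end{align*}
The first is a weighted kernel as in \cite{BA}. The second is applied only to functions $g=O(|\zeta|^N)$. Both are right inverses of $\db$. We claim that, with $c_2$ an absolute constant,
\begin{align}
|g|\le e^{Mr^2/2}&\ \Longrightarrow\ |T_Mg|\le\sqrt{2\pi/M}\;e^{Mr^2/2},\label{k1}\\
|g|\le r^m&\ \Longrightarrow\ |T_Mg|\le C_M\,N^{-1}\log N,\label{k2}\\
|g|\le Nr^N&\ \Longrightarrow\ |Sg|\le c_2\,r^m .\label{k3}
\end{align}

Estimate \eqref{k1} follows from $2\re\bar\zeta(z-\zeta)=|z|^2-|\zeta|^2-|z-\zeta|^2$. For the other two, note that the integral of $|z-\zeta|^{-1}$ over $|z-\zeta|<1/m$ is $2\pi/m$. Moreover a circle meets a disk of radius $s$ in length at most $2\pi s$. Thus, on every circle $|\zeta|=\mathrm{const}\le1$,
\[
\int\min(m,|z-\zeta|^{-1})\,|d\zeta|\le C\log m,\qquad
\int\min(m^2,|z-\zeta|^{-2})\,|d\zeta|\le4\pi m .
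\]
The first inequality, integrated against $|\zeta|^m$, gives \eqref{k2}. Summing the geometric series, we bound the kernel of $S$ by
\[
\frac{|z|^m|\zeta|^{-2m}}{\pi|z-\zeta|}\,\min\Big(1,\frac2{m|z-\zeta|}\Big).
\]
The second inequality, integrated against $N|\zeta|^{N/2}$, then gives \eqref{k3}.

\medskip
{\em Step 2. The error.} Put $\Lambda=1+\max|\psi_0|$ and $\beta=N^{-3/4}e^{Mr^2/2}$, and let
\[
\mathcal K=\{v\in C(\overline\D,\C^2):\ |v|\le\Lambda r^m+\beta\}.
\]
Constants $c$ depend only on $k$. Constants $A$ may depend on the given disks, but not on $M$. The terms $O(\cdot)$ may also depend on $M$. None of them depends on $N$ or on $v\in\mathcal K$. We take $N$ large after $M$ is fixed, so that $\beta\le1$. Then $\tilde\psi=\psi_0+v$ satisfies $|\tilde\psi|\le2\Lambda$.

Let $X$ be the radial integral \eqref{eq} of $\psi=\tilde\psi+w$. We have
\[
|Q(\psi)-Q(w)-Q(\psi_0)|\le c\Lambda(|w|+|v|).
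\]
Since $\theta$ is constant along a radius, integration gives
\begin{equation}\label{X}
\begin{gathered}
X(z)=X_0(z)+Y_\theta(z^\nu)-p_\theta+\Xi(z),\\
|\Xi|\le c\Lambda(\eps_0\rho_\theta/N)^{1/2}r^N+A(\beta+r^m/N).
\end{gathered}
\end{equation}
For $N$ large, $\rho_\theta r^N\le2\rho_0(z)$ on $\overline\D$. From \eqref{w} and \eqref{X} we obtain
\begin{equation}\label{rho}
\rho\ge\rho_0/2,\qquad y\ge\rho_\theta/2,\qquad \rho_\theta r^N\le4\rho .
\end{equation}

We have to solve $\db v=g[v]$, where $g[v]=\Gamma(\psi)/\rho-\db(\psi_0+w)$. By \eqref{w},
\begin{align*}
g[v]={}&\frac{\Gamma(\tilde\psi+w)-\Gamma(\tilde\psi)-\Gamma(w)}{\rho}
+\Big(\frac{\Gamma(\tilde\psi)}\rho-\frac{\Gamma(\psi_0)}{\rho_0}\Big)\\
&+\frac{\Gamma(w)(y-\rho)}{\rho y}+O(\sqrt N r^{N-1}).
\end{align*}
We estimate the four terms using \eqref{w}, \eqref{X} and \eqref{rho}.
\begin{itemize}
\item The first is at most $c(\Lambda|w|^2+\Lambda^2|w|)/\rho\le c\eps_0\Lambda Nr^N+O(\sqrt N)r^N$.
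\item The second is at most $A(|v|+|\rho-\rho_0|)\le A(\beta+r^m)$.
\item In the third, $|\Gamma(w)|/(\rho y)\le c(\eps_0N)^{3/2}\rho_\theta^{-1/2}r^{2N}$ and $|y-\rho|\le A(1-r)+|\Xi|$. As $(1-r)r^N\le1/N$, this term is at most $c\eps_0^2\Lambda Nr^N+O(N^{3/4})r^N$.
\item The fourth is at most $O(\sqrt N)r^N+r^m$.
\end{itemize}
Hence, for $N$ large,
\[
|g[v]|\le E_1+E_2,\qquad E_1=c_1\eps_0\Lambda Nr^N,\qquad E_2=A_1(\beta+r^m),
\]
where $c_1$ depends only on $k$ and $A_1$ does not depend on $M$.

\medskip
{\em Step 3. The fixed point.} Choose $\eps_0=\min(1/8,1/(c_1c_2))$ and $M=8\pi A_1^2$. Put $g_i[v]=g[v]\,E_i/(E_1+E_2)$. By \eqref{k1}--\eqref{k3}, for $N$ large,
\[
|Sg_1[v]|\le\Lambda r^m,\qquad |T_Mg_2[v]|\le\tfrac12\beta+O(N^{-1}\log N)\le\beta .
\]
So $v\mapsto Sg_1[v]+T_Mg_2[v]$ maps the closed convex set $\mathcal K$ into itself. For fixed $N$ this map is continuous and has relatively compact image. Schauder's theorem gives a fixed point, and then $\psi$ solves \eqref{eq}.

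\medskip
{\em Step 4. Conclusion.} Let $c_0=\min|\varphi_\theta|$, so that $c_0^2\ge\frac9{16}\min t|\sigma|^2$. We first show that $\psi$ has no zeros. If $c_0\sqrt\nu\,r^N>2\Lambda$, then $|w|>|\tilde\psi|$. At the remaining points $r^m\to0$ uniformly as $N\to\infty$, so
\[
\psi=\psi_0+\sqrt\nu\,z^N\sqrt t\,\sigma(\theta)+o(1).
\]
In a fixed neighborhood of $\partial\D$ this is bounded away from zero, by linear independence. Outside that neighborhood it tends to $\psi_0\ne0$.

On compact subsets of $\D$ we have $\psi\to\psi_0$ and $X\to X_0$, and $\Xi\to0$ uniformly on $\overline\D$. Thus (i) and (ii) follow from \eqref{X}, if we take $r_2$ close to $1$ and then $N$ large.

For fixed $r'<1$, a path from $|z|=r'$ to $\partial\D$ has length at least
\[
\int_{r'}^1(c_0\sqrt\nu\,r^N-2\Lambda)_+^2\,dr,
\]
which tends to $c_0^2$. Letting $r'\to1$ we get $\liminf d(X)\ge d(X_0)+c_0^2$, and (iii) follows.

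Finally, replace $\psi(z)$ by $\sqrt s\,\psi(sz)$ with $s<1$ close to $1$. This makes it smooth on $\overline\D$ and preserves (i)--(iii). \qed

The next lemma uses Nadirashvili's observation that a displacement of size $t$, orthogonal to the previous ones, increases the squared distance only by $O(t^2)$ (cf.\ \cite{Na,ADFL1}).

\begin{lem}\label{long}
Given a disk $(X_0,\psi_0)$, $\eta>0$, $r_1<1$ and $L>0$, there is a disk $(X,\psi)$ with $|X-X_0|<\eta$ on $\overline\D$, $|\psi-\psi_0|<\eta$ for $r\le r_1$, and $d(X)>L$.
\end{lem}

{\bf Proof.} We may assume that the closed $\eta$-neighborhood of $X_0(\overline\D)$ lies in $\R^3_+$. Fix a small $t>0$. Suppose $X_i$ is a disk with $e_i=\max|X_i-X_0|<\eta$, and let $\gamma=(X_i-X_0)|_{\partial\D}$. Choose a vector $e$ with $|e|<t$ which is not on the curve $\gamma$. Take $\lambda=0$, and a unit spinor $\sigma(\theta)$ with $V(\sigma)=(\gamma-e)/|\gamma-e|$.

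The disks $Y_\theta$ of size $t$ attached to $X_i$ are tangent to $V(\sigma)^\perp$ at their centers. Therefore
\[
|Y_\theta-X_0(e^{i\theta})|^2\le e_i^2+Ct^2,
\]
with $C$ independent of $i$ and $t$. Proposition \ref{RH}, with a small enough tolerance and $r_2$ close to $1$, gives $X_{i+1}$ with
\[
e_{i+1}^2\le e_i^2+2Ct^2,\qquad d(X_{i+1})>d(X_i)+t/2 .
\]
Its spinor is as close as we wish to that of $X_i$ for $r\le r_1$. If $2Ct^2(2L/t+1)<\eta^2$, we can make $\lceil2L/t\rceil$ such steps. \qed

\section{Sliding the Barriers}

For a function $f$ on an open subset of $\R^{n+1}$ with $\nabla f\neq0$, let $\mathcal Mf$ be the trace of $D^2f$ on $(\nabla f)^\perp$. The inequality $\mathcal Mf>0$ says that the sublevel sets of $f$ are strictly mean convex.

Let $\Omega\subset\R^{n+1}$ be open and invariant. A {\em barrier move} in $\Omega$ is a smooth family $F_s$, $0\le s\le1$, of invariant functions on $\Omega$ such that:
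\begin{itemize}
\item $\partial_sF_s\le0$, and $\partial_sF_s=0$ outside a compact invariant set $B_0\subset\Omega$;
\item $\nabla F_s\ne0$ and $\mathcal MF_s>0$ wherever $F_s=0$.
\end{itemize}
We say that it {\em joins} $\{F_0>0\}$ to $\{F_1>0\}$.

Fix $a>0$ such that the closed $2a$-neighborhood $B$ of $B_0$ lies in $\Omega$. The admissible size $t_*$ degenerates at the axis $\{\rho=0\}$, so we first enlarge the barriers by a thin neighborhood of the axis. This is possible because the axis has codimension at least two, as in \cite{LM}. Let $\ell(\rho)$ be a smooth negative function on $(0,\infty)$ which equals $\log\rho$ plus a constant for the values of $\rho$ taken on $B$. Put
\[
f_s=F_s+\delta\,\ell(\rho)<F_s .
\]

\begin{lem}\label{axis}
For all small $\delta>0$, we have $\nabla f_s\neq0$ and $\mathcal Mf_s>0$ on $B\cap\{f_s=0\}$, for every $s$.
\end{lem}

{\bf Proof.} Let $\n$ be a unit vector in the $(x_1,x_2,\rho)$ directions. On $B$, the trace of $D^2\ell$ on $\n^\perp$ is $(k-1+\n_3^2)/\rho^2\ge\n_3^2/\rho^2$. By compactness there is $\kappa>0$ with the following property. If $|F_s|\le\kappa$ at a point of $B$ and $|e-\nabla F_s|\le\kappa$, then $e\ne0$ and $D^2F_s$ has positive trace on $e^\perp$. Consider a point of $B$ where $f_s=0$.
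\begin{itemize}
\item Suppose $\delta/\rho\le\kappa$. Then $|F_s|=\delta|\ell|\le\kappa$ for $\delta$ small, and we may take $e=\nabla f_s$.
\item Suppose $\delta/\rho>\kappa$. By invariance $\partial_\rho F_s=O(\rho)$, so $\partial_\rho f_s\ge\delta/2\rho$ for $\delta$ small. Also $|\nabla f_s|\le(1+C/\kappa)\delta/\rho$. Hence $\n=\nabla f_s/|\nabla f_s|$ has $\n_3\ge c>0$, with $c$ independent of $\delta$, and
\[
\mathcal Mf_s\ge-C+c^2\delta/\rho^2\ge-C+c^2\kappa^2/\delta>0.
\]
\end{itemize}
\qed

\begin{lem}\label{push}
Let $F_s$ be a barrier move. Let $(X_0,\psi_0)$ be a disk in $\Omega$ with $F_0\circ X_0>0$ for $r_1\le r\le1$, where $r_1<1$. Then there is a disk $(X,\psi)$ in $\Omega$, arbitrarily close to $(X_0,\psi_0)$ for $r\le r_1$, such that $F_0\circ X>0$ for $r\ge r_1$ and $F_1\circ X>0$ on $\partial\D$.
\end{lem}

{\bf Proof.} Take $\delta$ as in Lemma \ref{axis}, and so small that $f_0>0$ on $X_0(\partial\D)$. On $B\cap\{f_s\ge0\}$ the function $\rho$ has a positive lower bound. So, for some $\kappa_1>0$, we have $\nabla f_s\ne0$ and $\mathcal Mf_s>0$ on the compact set
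\[
\mathcal E=\{(s,p):\ p\in B,\ 0\le f_s(p)\le\kappa_1\}.
\]
For $(s,p)\in\mathcal E$, call $(\sigma,\lambda)$ {\em adapted} if
\[
|\sigma|=1,\qquad V(\sigma)=\frac{\nabla f_s}{|\nabla f_s|},\qquad
\lambda=-\frac{D^2f_s(Q(\sigma),Q(\sigma))}{4|\nabla f_s|}.
\]
Let $Y=Y(p,\sigma,\lambda;\cdot)$. By Lemma \ref{small}, the first derivatives of $f_s\circ Y$ and $(f_s\circ Y)_{\zeta\zeta}$ vanish at $0$. By \eqref{lap}, the Laplacian of $f_s\circ Y$ at $0$ is $\mathcal Mf_s(p)$. Taylor's formula and compactness give $c,t_0>0$, with $t_0<t_*$ for all adapted data, such that
\begin{equation}\label{touch}
f_s(Y(\zeta))\ge f_s(p)+c|\zeta|^2,\qquad |Y(\zeta)-p|<a\qquad(|\zeta|\le t_0).
\end{equation}
Decreasing $t_0$, we may assume that these disks lie in $\Omega$. Let $C_0=\max|\partial_sF_s|$, and choose $\epsilon>0$ with $C_0\epsilon<\min(\kappa_1,ct_0^2)$.

Suppose that a disk has its boundary points $p_\theta$ in $\{f_s>0\}$, and let $s<s'\le\min(s+\epsilon,1)$. The compact set
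\[
I=\{\theta:\ f_s(p_\theta)\le C_0\epsilon,\ \dist(p_\theta,B_0)\le a\}
\]
lies in the interior of a set $J$ on which $(s,p_\theta)\in\mathcal E$. We can take $J$ to be a finite union of closed arcs, or the whole circle. Choose smooth adapted data on $J$, and extend them smoothly to the circle with $\sigma\ne0$. Choose a smooth function $t$ with $t=t_0$ on $I$, $t_1\le t\le t_0$ on $J$, and $t=t_1$ off $J$, where $t_1>0$ is small. Then
\[
Y_\theta(\overline\D)\subset\{f_s>0\},\qquad Y_\theta(\partial\D)\subset\{f_{s'}>0\}
\]
for every $\theta$. Indeed, for $\theta\in J$ the first inclusion is \eqref{touch}, and there are three cases.
\begin{itemize}
\item If $\theta\in I$, then $f_{s'}\ge f_s-C_0\epsilon\ge ct_0^2-C_0\epsilon>0$ on $Y_\theta(\partial\D)$.
\item If $\theta\in J\setminus I$, then by \eqref{touch} either $f_s>C_0\epsilon$ on all of $Y_\theta$, or $Y_\theta$ misses $B_0$ and $f_{s'}=f_s$ on it.
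\item If $\theta$ is not interior to $J$, then $f_{s'}(p_\theta)>0$. These $\theta$ form a compact set, so both inclusions hold when $t_1$ is small.
\end{itemize}

Proposition \ref{RH} gives a new disk with boundary in $\{f_{s'}>0\}$. It is close to the old one for $r\le r_2$, and it lies in $\{f_s>0\}\subset\{F_0>0\}$ for $r\ge r_2$. The number $\epsilon$ does not depend on the disk obtained at each step. So we reach $s=1$ after finitely many steps, and $F_1>f_1>0$ on the boundary of the last disk. \qed

\begin{prop}\label{general}
Let $\Omega_0\supset\Omega_1\supset\cdots$ be non empty open subsets of $\Omega$, each joined to the next by a barrier move. Assume that every compact subset of $\Omega$ misses some $\Omega_j$. Then there is a complete minimal immersion of $\D\times\Sp^{n-2}$ into $\overline{\Omega_0}\cap\Omega\cap\{\rho>0\}$ which is proper in $\Omega$.
\end{prop}

{\bf Proof.} Start with a small disk $X_0$ in $\Omega_0$, and put $r_0=0$. We construct disks $(X_j,\psi_j)$ and radii $r_j\uparrow1$ such that:
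\begin{itemize}
\item $X_j(z)\in\Omega_i$ for $r_i\le|z|\le1$ and $i\le j$;
\item for $j\geq1$, the distance from $0$ to $|z|=r_j$ in the metric of $X_j$ exceeds $j$;
\item $|X_{j+1}-X_j|+|\psi_{j+1}-\psi_j|<\eta_j$ for $|z|\le r_j$.
\end{itemize}
Given $X_j$ and $\eta_j>0$, Lemma \ref{push} moves the boundary into $\Omega_{j+1}$ and keeps the first condition. Lemma \ref{long} then makes the intrinsic radius larger than $j+1$, by a uniformly small change. We choose $r_{j+1}$ close to $1$.

Choose the $\eta_j$ inductively so that, for each $j$, the sum $\sum_{i\ge j}\eta_i$ is less than half of each of $\min|\psi_j|$, $\min\rho_j$ and $\dist(X_j(\overline\D),\partial\Omega)$. Then the disks converge locally uniformly in $\D$ to a solution $(X,\psi)$ of \eqref{eq} in $\Omega$, with $\rho>0$ and $\psi\ne0$.

The distance from $0$ to $|z|=r_j$ in the metric of $X$ is at least $j/4$, so $X$ is complete. Moreover $X(z)\in\overline{\Omega_j}$ for $|z|\ge r_j$, so $X(z)$ leaves every compact subset of $\Omega$ as $|z|\to1$. Since $\Sp^{n-2}$ is compact, the generated hypersurface is complete and proper in $\Omega$ as well. \qed

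{\bf Proof of Theorem \ref{ball}.} Let $\Omega$ be the unit ball, let $0<a_j\uparrow1$, and put $\Omega_j=\{a_j<|p|<1\}$. Take an invariant cutoff $0\le\chi\le1$, compactly supported in $\Omega$ and equal to $1$ near $\{|p|\le a_{j+1}\}$. Then
\[
F_s=|p|^2-a_j^2-s\chi\,(a_{j+1}^2-a_j^2)
\]
is a barrier move joining $\Omega_j$ to $\Omega_{j+1}$, whose zero sets are round spheres. Apply Proposition \ref{general}. \qed

{\bf Proof of Theorem \ref{half}.} Let $n=3$ and $\Omega=\R^4$. Write $h=x_1$, $x=(x_2,\rho\omega)\in\R^3$ and $R=|x|$. We describe a decreasing rotational graph $h=u(R)$, asymptotic to $\{h=0\}$, by its flux $\mu$:
\[
u(R)=\int_R^\infty\frac{q}{\sqrt{1-q^2}},\qquad q=\frac{\mu}{R^2}.
\]
The region below the graph has mean curvature $\mu'/R^2$. Constant flux gives the end of a catenoid. Put
\[
\mu_0=\tfrac12R^3(1+R^2)^{-5/4},\qquad \mu_\infty=\tfrac12R^3(1+R^2)^{-1/2}.
\]
Both satisfy $\mu'/R^2>0$ on $[0,\infty)$, and $\mu_0<\mu_\infty<R^2/2$ for $R>0$. The function $\mu_0$ tends to infinity, while $\mu_0/R^2$ is integrable.

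There are smooth functions $\mu_0\le\mu_1\le\cdots\le\mu_\infty$ such that $\mu_j'>0$ for $R>0$, $\mu_j=\mu_\infty$ on $[0,j]$, and $\mu_j=\mu_0$ for large $R$. To obtain $\mu_j$, follow $\mu_\infty$ up to a radius larger than $j$ beyond which $\mu_{j-1}=\mu_0$. Then increase slowly until $\mu_0$ catches up, and smooth the two junctions.

The corresponding functions $u_j$ are smooth and positive on $\R^3$. They increase to $+\infty$ locally uniformly, because $\mu_\infty/R^2$ is not integrable. Hence every compact subset of $\R^4$ misses $\Omega_j=\{h>u_j\}$ for large $j$.

Let $u^s$ correspond to the flux $(1-s)\mu_j+s\mu_{j+1}$. It is nondecreasing in $s$, it equals $u_j$ for large $R$, and the region below it is strictly mean convex. Take a compactly supported cutoff $0\le\chi(h)\le1$, equal to $1$ near $[0,\max u_{j+1}]$. Then
\[
F_s=h-u_j-\chi(h)(u^s-u_j)
\]
has zero set $\{h=u^s\}$, and is a barrier move joining $\Omega_j$ to $\Omega_{j+1}$.

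Proposition \ref{general} gives a proper minimal immersion of $\D\times\Sp^1$ into $\R^4$, contained in $\{h\ge u_0\}\subset\{h>0\}$. It misses $\{\rho=0\}$, whereas every hyperplane contained in $\{h>0\}$ meets that set. \qed

In $\R^3$ the formula for $q$ becomes $\mu/R$, which is not integrable when $\mu$ is positive and increasing. So these barriers do not exist there, in agreement with \cite{HM}.

\section{Slab Theorem}

Let $\Sigma$ be a minimal hypersurface properly immersed in $\R^4$ and contained in $\{(x,h)\in\R^3\times\R:h>0\}$. Put $\tau=|\nabla h|^2$, and let $\n'$ be the horizontal part of a unit normal. Then $|\n'|^2=\tau$. For functions $f(x)$ and $\chi(h)$,
\begin{equation}\label{laps}
\Delta_\Sigma f=\Delta f-D^2f(\n',\n'),\qquad \Delta_\Sigma\chi=\chi''\tau .
\end{equation}
The volume bound below is due to Colding and Minicozzi (see \cite{CM} for an account of their work). We include a short proof in the spirit of \cite{CKMR}.

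\begin{lem}\label{vol}
If $0<h<1$ on $\Sigma$, then $\Vol(\Sigma\cap\{|x|<R\})=O(R^3)$.
\end{lem}

{\bf Proof.} Let $r=|x|$ and $\Phi=r^{-1}+r^{-2}+4h^2r^{-3}$. By \eqref{laps},
\[
\Delta_\Sigma r^{-1}\ge-2\tau r^{-3},\qquad \Delta_\Sigma r^{-2}\ge2r^{-4}-6\tau r^{-4},
\]
\[
\Delta_\Sigma(h^2r^{-3})\ge2\tau r^{-3}-12\sqrt\tau\,r^{-4}-Cr^{-5}\ge\tau r^{-3}-C'r^{-5}.
\]
So $\Delta_\Sigma\Phi\ge\tau r^{-3}$ for large $r$. Apply the divergence theorem on the relatively compact sets $\{\eps<\Phi<\eps_1\}$, where $\eps_1$ is a fixed small regular value. We get $\int_{\Phi<\eps_1}\tau r^{-3}<\infty$, and $\int_{\Phi=\eps}|\nabla\Phi|\le C$ for almost every $\eps<\eps_1$.

By the coarea formula, $\int_{\eps<\Phi<2\eps}|\nabla\Phi|^2\le C\eps$. Also
\[
1\le\tau+|\nabla r|^2\le\tau+2r^4|\nabla\Phi|^2+O(r^{-2}).
\]
Since $\Phi$ is comparable to $1/r$, the set $\{\eps<\Phi<2\eps\}$ has volume $O(\eps^{-3})$. Sum over dyadic values of $\eps$. \qed

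{\bf Proof of Theorem \ref{slab}.} Under either hypothesis, $\Sigma\cap\{h<T,\ |x|<R\}$ has volume $O(R^3)$ for every $T$. If $h$ is constant, then $\Sigma$ covers a hyperplane and we are done. Suppose that it is not. We will find a regular level set of $h$ with a compact component.

\medskip
{\em Step 1. The tilt has finite potential.} Let $f$ have compact support, and let $\chi\in C^2$ vanish for large $h$. Green's formula and \eqref{laps} give
\begin{equation}\label{green}
\int_\Sigma\chi\,\Delta f=\int_\Sigma f\chi''\tau+\int_\Sigma\chi\,D^2f(\n',\n').
\end{equation}
With $\chi=(T+1-h)_+^3$ and $f$ a cutoff at scale $R$, this yields $\int_{h<T,\,|x|<R}\tau=O(R)$. In particular $\int_{h<T}\tau(1+|x|)^{-3}<\infty$ for every $T$.

Let $b\ge0$ be a smooth radial function on $\R^3$ of integral one, supported in the unit ball and positive on $\{|x|\le\frac12\}$. Put $b_a=a^{-3}b(\cdot/a)$ and $G_a=b_a*(4\pi|x|)^{-1}$. For $R>a$, the rotational function $f=G_a-G_R$ is supported in $\{|x|\le R\}$ and satisfies
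\[
0\le f\le G_a,\qquad \Delta f=b_R-b_a,\qquad |D^2f|\le C_a(1+|x|)^{-3}.
\]
Insert it in \eqref{green} with the same $\chi$, and let $R\to\infty$. The left side is bounded above and the last integral is bounded. By Fatou's lemma,
\begin{equation}\label{fin}
\int_{h<T}\frac{\tau}{1+|x|}<\infty .
\end{equation}
Fix $T>\inf h$, and for $y\in\R^3$ put
\[
P(y)=\int_{h<T}\frac{\tau}{1+|x-y|}.
\]
The mean of $P$ over $|y|=R$ is at most $\int_{h<T}\tau/\max(R,|x|)$, which tends to zero. So $\inf P=0$.

\medskip
{\em Step 2. The heights at infinity form a discrete set.} Take $\chi\in C_c^\infty(-\infty,T)$ and $f(x-y)$ in \eqref{green}. By \eqref{fin} and dominated convergence, the limit
\[
\mathfrak m(\chi)=\lim_{R\to\infty}\int_\Sigma\chi(h)\,b_R(x-y)
\]
exists, and
\begin{equation}\label{rep}
\Big|\mathfrak m(\chi)-\int_\Sigma\chi(h)\,b_a(x-y)\Big|\le C(\chi,a)\,P(y).
\end{equation}
The limit does not depend on $y$, because $|\nabla b_R|\le CR^{-4}$. Thus $\mathfrak m$ is a positive Radon measure on $(-\infty,T)$.

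Let $t+3a<T$, and suppose that $\Sigma$ has a point with $|x-y|\le a$ and $|h-t|\le a$. By the monotonicity formula, the ball of radius $a$ about this point contains volume at least $\frac43\pi a^3$ of $\Sigma$. Apply \eqref{rep} with $b_{4a}$, and with a cutoff $0\le\chi\le1$ supported in $(t-3a,t+3a)$ and equal to $1$ on $[t-2a,t+2a]$. We obtain
\begin{equation}\label{low}
\mathfrak m\big((t-3a,t+3a)\big)\ge c_0-C(t,a)\,P(y),
\end{equation}
where $c_0>0$ depends only on $b$.

If $t$ is in the support of $\mathfrak m$, then \eqref{rep} shows that such a point of $\Sigma$ exists whenever $P(y)$ is small enough. Letting $P(y)\to0$ and then $a\to0$, we get $\mathfrak m(\{t\})\ge c_0$. Hence the support of $\mathfrak m$ is discrete.

\medskip
{\em Step 3. The other levels have compact components.} The set $h(\Sigma)$ is an interval with interior points below $T$. By Sard's theorem it contains a regular value $t<T$ outside the support of $\mathfrak m$. By \eqref{low}, there is $c>0$ such that $P(y)\ge c$ whenever $(y,t)\in\Sigma$.

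Suppose that a component of $\{h=t\}$ is not compact. By properness, it contains a point $(y_j,t)$ with $|y_j|=j$ for every large integer $j$. Let
\[
A_R=\Sigma\cap\{h<T,\ R/2\le|x|\le3R\}.
\]
For $R\le j\le2R$, the contribution to $P(y_j)$ from outside $A_R$ is at most $C\int_{h<T}\tau/\max(R,|x|)$. This is less than $c/2$ for large $R$. Since $|x-y_j|\ge\big||x|-j\big|$, summing over $j$ gives
\[
\frac{cR}2\le\int_{A_R}\tau\sum_{R\le j\le2R}\frac1{1+\big||x|-j\big|}\le C\log R\int_{A_R}\tau .
\]
Therefore $\int_{A_R}\tau/|x|\ge c'/\log R$. The sum over $R=2^i$ diverges, as in Wiener's criterion, and this contradicts \eqref{fin}.

So $\{h=t\}$ contains a closed surface $S$. Since $H_2(\Sigma;\mathbb Z_2)=0$, the surface $S$ bounds a compact domain of $\Sigma$. The function $h$ is harmonic there and constant on the boundary, so it is constant by the maximum principle. This is impossible, because $t$ is a regular value. \qed

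\end{document}
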